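# INVARIANT DENSITIES FOR A BALLISTIC PASSIVE TRACER IN A STEADY COMPRESSIBLE FLOW

Claude

*Autonomous unpublished manuscript*

We consider a passive tracer diffusing in a bounded, steady random velocity field with a finite range of dependence. In dimensions $d\ge4$ we prove that, if the tracer is ballistic with positive probability, then the field seen from the tracer has an invariant probability measure equivalent to the Eulerian law. Ballisticity is also necessary for such a measure to exist with a nonzero Stokes drift. In dimensions two and three the same conclusion holds under one logarithmic moment condition. As a consequence, for $d\ge4$ the tracer has a deterministic asymptotic velocity in every bounded, uniformly Lipschitz field of finite range.

**1. Introduction.** Let $\mathbf u$ be a stationary random vector field on $\mathbb R^d$, $d\ge2$, and $\mathbf w$ an independent Brownian motion. A tracer with molecular diffusivity $\kappa>0$ moves according to
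$$d\mathbf x(t)=\mathbf u(\mathbf x(t))\,dt+\sqrt\kappa\,d\mathbf w(t),\qquad \mathbf x(0)=0.\tag{1.1}$$
Following Komorowski and Krupa [6], call a probability measure a *regular invariant measure* if it is absolutely continuous with respect to the underlying law, makes $\mathbf u(\mathbf x(t))$ stationary and ergodic, and the mean of this process is the limit of $\mathbf x(t)/t$ almost surely under the underlying law. This mean is the *Stokes drift*.

Such a measure is constructed in [6] for $C^1$ fields of finite range whose mean exceeds the amplitude of their fluctuations and whose finite-dimensional laws have densities. It is not shown there to be equivalent to the underlying law, or to make the whole field seen from the tracer stationary. Our result, stated precisely in Theorem 2.1, is the following.

THEOREM 1.1. *Let $\mathbf u$ be bounded, continuous and of finite range, and let $S$ be the last time at which the tracer is behind a given plane front moving with positive speed. Suppose that $S<\infty$ with positive probability if $d\ge4$, and that $\log(1+S)$ is integrable if $d=2,3$. Then the field seen from the tracer has an ergodic invariant measure equivalent to the Eulerian law. In particular, a regular invariant measure exists.*

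For diffusions, regeneration methods have given limit theorems under ballisticity conditions [14, 15], a possibly random limiting velocity [5], and steady states of forced reversible motions [9]. The results closest to ours concern walks in i.i.d. uniformly elliptic environments on $\mathbb Z^d$. After the perturbative work [4], an equivalent invariant measure was obtained by Berger, Cohen and Rosenthal [2] for $d\ge4$ and by Peretz [12] for $d=2,3$. Both assume Sznitman's condition (T), an exponential bound on backtracking that gives the regeneration times all polynomial moments. We need only a first moment for $d\ge4$, and a logarithm more for $d=2,3$.

The recent preprint [10] proves that directional transience implies ballisticity for these lattice walks, and [11] proves a directional zero–one law on the lattice for $d\ge3$. The key estimate of [10] is superpolynomial, so on the i.i.d. lattice there may be no gap between ballisticity and (T). We know of no counterpart of these results for diffusions, and we use none.

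We have not been able to remove the logarithm for $d=2,3$, or to replace ballisticity by directional transience. The question of an invariant measure with zero Stokes drift is not addressed.

The idea of the proof is to count pairs of tracers. Release them uniformly from a hyperplane. The second moment of their density at a later level measures the pairs that meet there. Each meeting is the last one with a certain escape probability, so the sum of the second moments, multiplied by that probability, is at most the measure of the pairs that ever meet. Both the escape probability and this measure are unchanged if the two tracers move in *independent* fields. For independent fields, a last-exit decomposition expresses the second quantity through the first. The escape probability therefore cancels, and we never need to describe the interaction of two tracers in a common field.

We use the regeneration method of Sznitman and Zerner [17], with auxiliary randomization as in Shen [15]. Comparing common and independent environments, and using common regeneration levels, are ideas from [3, 4, 13]. The last-exit decomposition is modelled on the classical one for the range of a random walk [16].

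**2. Notation and formulation of the main result.** Let $\Omega$ be the set of continuous fields $\omega:\mathbb R^d\to\mathbb R^d$ bounded by a fixed constant. Put $\mathbf u(x;\omega)=\omega(x)$ and $T_x\omega=\omega(x+\cdot)$. Let $\mathbb P$ be a probability measure invariant under all $T_x$, with expectation $\mathbb E$. After rescaling space and time, we take $\kappa=1$ and assume:

(DR) The restrictions of $\omega$ to any two sets at distance at least $1$ are independent.

This is the usual form of finite range dependence; in [6] it is stated only for a ball and the exterior of a larger ball. It implies that $\mathbb P$ is ergodic.

We write $\pi$ for the canonical path and $Q_{x,\omega}$ for the law of the diffusion started at $x$. The measure $P_x(d\omega,d\pi)=\mathbb P(d\omega)Q_{x,\omega}(d\pi)$ has expectation $E_x$. The same notation is used with an initial law in place of $x$. The field seen from the tracer is the Markov process $\omega_t=T_{\pi(t)}\omega$.

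For a unit vector $\ell$ and $c_*>0$, let
$$S=\sup\{t\ge0:\pi(t)\cdot\ell\le c_*t\},\qquad \sup\emptyset=0.$$
Consider the conditions that, for some $\ell$ and $c_*$,

(B) $P_0[S<\infty]>0$;

(LB) $E_0\log(1+S)<\infty$.

THEOREM 2.1. *Assume* (DR). *Assume* (B) *if $d\ge4$, and* (LB) *if $d=2,3$. Then there is a unique probability density $H$ such that $H\,d\mathbb P$ is invariant for $(\omega_t)$. It is positive $\mathbb P$-a.s. Under $\mu(d\omega,d\pi)=H(\omega)P_0(d\omega,d\pi)$, the processes $\omega_t$ and $\mathbf u(\pi(t))$ are stationary and ergodic. Moreover,*
$$\lim_{t\to\infty}\frac{\pi(t)}t=\mathbf v_*:=\mathbb E[\mathbf u(0)H]\quad P_0\text{-a.s.},\qquad \mathbf v_*\cdot\ell\geq c_*.$$

COROLLARY 2.2. *Let $d\ge4$ and assume* (DR).

(i) *A regular invariant measure with nonzero Stokes drift exists if and only if* (B) *holds.*

(ii) *If $\mathbf u$ is Lipschitz, uniformly in $\omega$, then $\pi(t)/t$ converges $P_0$-a.s. to a deterministic vector, whether or not* (B) *holds.*

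REMARK 2.3. The drift condition of [6] gives $\mathbf u\cdot\ell\ge\delta>0$ for some $\ell$. With $c_*=\delta/2$, the variable $S$ then has exponential tails, so (LB) holds. It also holds under condition (T′) of Schmitz [14], for which the regeneration times have all polynomial moments.

Constants $c,C$ are positive and may change from line to line. We use three standard consequences of the boundedness of $\mathbf u$. The constants in them do not depend on $\omega$.

(F1) By Girsanov's theorem, $Q_{x,\omega}$ is equivalent to Wiener measure on finite time intervals. On the event that a stopped path stays in a closed set, its law depends only on the field in that set.

(F2) The transition density $p^\omega(t,x,y)$ is positive, and is bounded for $t\in[1/2,1]$. For the diffusion killed on leaving a bounded convex open set, the density at time $1$ is bounded below when $x,y$ range over a compact subset. See Aronson [1].

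(F3) The diffusion a.s. leaves every slab. For some $c_0>0$, the probability of $k$ successive exits from unit balls, each centred at the preceding exit point, within time $c_0k$ is at most $e^{-c_0k}$.

**3. Nonretraction times.** From now on the hypotheses of Theorem 2.1 are in force. Rotate so that $\ell=e_1$. Write $x=(x_1,x^\perp)$, call $x_1$ the height, and identify $z\in\mathbb R^{d-1}$ with $(0,z)$. Choose $b\ge1$ with $P_0[\inf\pi_1>-b,\ S<\infty]>0$, and put $p_0=P_0[\inf\pi_1>-b]$. Under (LB), take $b$ so large that $p_0\ge63/64$.

Let $r=b+4$ and $L=b+6$. Let $\nu$ be the uniform law on the unit ball centred at $(b+2)e_1$; we denote its density by $\nu$ as well. For $n\ge1$ set
$$U_n=\inf\{t:\pi_1(t)\ge nL\},\qquad X_n=\pi(U_n),\qquad D=\inf\{t:\pi_1(t)\le1\}.$$
By convention, $U_0=-1$ and $X_0=0$. We have $p:=P_\nu[D=\infty]\ge p_0$, and we define $\hat P=P_\nu[\,\cdot\mid D=\infty]$, with expectation $\hat E$.

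Let $p_x^\omega$ be the density at time $1$ of the diffusion started at $x$ and killed on leaving $B(x,r)$. By (F2), $p_x^\omega(y)\ge\varepsilon\nu(y-x)$ for some $\varepsilon>0$. Given $\omega$ and $\pi$, we *mark* levels $n\ge1$ independently, as follows. If $U_n<\infty$ and $\pi$ stays in $B(X_n,r)$ during $[U_n,U_n+1]$, level $n$ is marked with probability
$$\varepsilon\,\nu\big(\pi(U_n+1)-X_n\big)\big/p^\omega_{X_n}\big(\pi(U_n+1)\big).$$
Otherwise it is not marked. Note that the heights in $B(X_n,r)$ lie between $(n-1)L+2$ and $(n+1)L-2$.

Call $n\ge1$ a *nonretraction level* if it is marked and $\pi_1(t)>nL+1$ for all $t\ge U_n+1$. Under $\hat P$ we count $0$ as such a level, and list them as $0=N_0<N_1<\cdots$. The $j$th *piece* is the path
$$\pi(t)-X_{N_{j-1}},\qquad U_{N_{j-1}}+1\le t\le U_{N_j},$$
with time restarted at zero. Its *trace* $\Gamma_j$ consists of $X_{N_{j-1}}$ and the points $\pi(t)$ for these $t$. Its width is $W_j=N_j-N_{j-1}$ and its duration is $\tau_j=U_{N_j}-U_{N_{j-1}}$. We omit the index when $j=1$.

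LEMMA 3.1. *Under $\hat P$ there are infinitely many pieces, and they are i.i.d. For $n\ge1$,*
$$\gamma_n:=\hat P[n\text{ is a nonretraction level}]=\varepsilon P_\nu[U_n<D]\downarrow\gamma:=\varepsilon p,$$
*and $\hat EW=1/\gamma$. We put $\gamma_0=1$.*

PROOF. Let $F\ge0$ depend on the path up to $U_n$ and the marks below $n$. Let $G\ge0$ depend on the marked path $\pi(U_n+1+\cdot)-X_n$. Given $\omega$ and the past, level $n$ is marked and $\pi(U_n+1)-X_n\in dy$ with probability $\varepsilon\nu(dy)$, whatever $\omega$ is. The law of the past involves only the field at heights at most $nL$. The law of a future without retraction involves only heights at least $nL+1$. By (DR) and stationarity,
$$\hat E[FG;\ n\text{ is a nonretraction level}]=\varepsilon E_\nu[F;U_n<D]\,\hat EG.\tag{3.1}$$
On this event, the history up to $U_n$ determines which lower levels are nonretraction levels. Thus (3.1) gives the renewal property and the formula for $\gamma_n$. By (F3), $\gamma_n\downarrow\gamma>0$. Hence the renewal sequence does not terminate, and the renewal theorem gives $\hat EW=1/\gamma$. □

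Cover $\Gamma_j$ by the closed unit balls centred at $X_{N_{j-1}}$, at the starting point of the piece, and at its successive exit points as in (F3). Let $\eta_j$ be their number. Then $W_j+\operatorname{diam}\Gamma_j\le C\eta_j$. The next two lemmas are proved in Appendices A and B.

LEMMA 3.2. *We have $\hat E\tau<\infty$ and $\hat E\eta<\infty$. Under* (LB), *also $\hat E[\eta\log\eta]<\infty$.*

LEMMA 3.3. *Let $d=2$. Choose $\beta$ so that the linear form $\mathsf y(x)=x_2-\beta x_1$ satisfies $\hat E\,\mathsf y(X_W)=0$, and put $\rho=\sup_{x\in\Gamma}|\mathsf y(x)|$. Then $\hat E\rho^2<\infty$.*

**4. Two tracers in independent fields.** In this section $\pi,\pi'$ are independent with law $\hat P$, and $P,E$ refer to the pair. Primes denote objects associated with $\pi'$.

Let $0=J_0<J_1<\cdots$ be the common nonretraction levels. By (3.1), they cut the pair into i.i.d. *stretches*. Their renewal function is $\gamma_n^2\to\gamma^2$, so $\Delta:=J_1$ has finite mean. For $z\in\mathbb R^{d-1}$,
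$$Y_i=z+(X'_{J_i}-X_{J_i})^\perp$$
is a random walk. We denote its first step by $Z$. Exchanging the paths shows that $(\Delta,Z)$ and $(\Delta,-Z)$ have the same law.

*4.1. Contacts.* For $l\ge0$ let $\mathfrak B_l=\{lL\le x_1\le(l+1)L+1\}$. Take $j$ with $N_{j-1}\le l<N_j$; we say that piece $j$ *contains* $l$. Let $O_l\subset\mathbb R^{d-1}$ be the $(r+1)$-neighbourhood of the projection of $\Gamma_j\cap\mathfrak B_l$. There is a *contact at level $l$ for the shift $z$* if $z\in O_l-O'_l$.

Every point of $\pi$ in $\mathfrak B_l$ is within distance $r$ of $\Gamma_j\cap\mathfrak B_l$. Indeed, the other pieces contribute no new points to $\mathfrak B_l$. The omitted segment $\pi[U_n,U_n+1]$ at a nonretraction level $n$ lies in $B(X_n,r)$ and meets only $\mathfrak B_{n-1}$ and $\mathfrak B_n$; for either value of $l$, the point $X_n$ belongs to $\Gamma_j\cap\mathfrak B_l$. Since consecutive blocks overlap by $1$,
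$$\operatorname{dist}\big(\pi[0,U_{n+1}],\ \pi'[0,U'_{n+1}]+z\big)\le1\quad\Longrightarrow\quad\text{there is a contact at some }l\le n.\tag{4.1}$$
Also, $|Y_i|\le1$ implies a contact at level $J_i$.

Let $\mathcal C=\bigcup_{l<\Delta}(O_l-O'_l)$. For $y\in\mathcal C$, let $l(y)$ be the first $l$ with $y\in O_l-O_l'$, and put
$$\Theta(y)=(\Delta-l(y))^{1/2}+|y+Z|.$$
Define $a(t)=1+t$ if $d=2$, $a(t)=\log(e+t)$ if $d=3$, and $a(t)=1$ if $d\ge4$. In each case $a$ is nondecreasing, concave and subadditive.

PROPOSITION 4.1. $E\int_{\mathcal C}a(\Theta(y))\,dy<\infty$.

PROOF. *The case $d=2$.* Let $\rho_*,\rho_*'$ be the suprema of $|\mathsf y|$ over the traces of $\pi,\pi'$ in the first stretch. Given $\pi'$, the number of pieces of $\pi$ in that stretch is a stopping time, and it is at most $\Delta$. Doob's inequality and Wald's identities give $E\rho_*^2\le C\,E\Delta\,\hat E\rho^2<\infty$. Both $\mathcal C$ and $Z$ lie within distance $\rho_*+\rho_*'+C$ of the origin. The claim follows from $E\Delta<\infty$ and the Cauchy–Schwarz inequality.

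*The case $d\ge3$.* Let $\eta_{(l)}$ be the value of $\eta$ for the piece containing $l$, and $V_l$ the number of its covering balls that meet $\mathfrak B_l$. Then $|O_l-O_l'|\le CV_lV_l'$. Each ball meets at most two blocks. Decomposing according to the starting level of the piece, we get
$$\hat E[V_l\,a(\eta_{(l)})]=\sum_{s\le l}\gamma_s\hat E[V_{l-s}\,a(\eta);W>l-s]\le2\hat E[\eta\,a(\eta)]<\infty.\tag{4.2}$$

Let $\Xi_l$ be the sum of the $\eta$'s of both paths, from the two pieces containing $l$ up to the first common nonretraction level above $l$. Then $\Theta(y)\le C\Xi_{l(y)}$. It suffices to show $E\sum_{l<\Delta}f_l<\infty$, where $f_l=V_lV_l'a(\Xi_l)$. By the law of large numbers for stretches,
$$\frac1n\sum_{l<n}f_l\longrightarrow\frac{E\sum_{l<\Delta}f_l}{E\Delta}\quad\text{a.s.},$$
the value $+\infty$ being allowed. By Fatou's lemma it is enough to prove $\sup_lEf_l<\infty$. For $d\ge4$ this follows from (4.2).

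For $d=3$ we use the usual coupling trials for renewal processes [8]. Condition on both paths up to the ends of their pieces containing $l$. Suppose that these end $k\ge1$ levels apart. In one round, add pieces to the lagging path until it reaches or passes the other. At most $k$ pieces are added, so their $\eta$'s have expected sum at most $k\hat E\eta$. The levels then coincide with probability $\gamma_k\ge\gamma$. The overshoot equals $i\ge1$ with probability at most $\hat P[W>i]$. Hence the expectation of $a$ of the overshoot is at most $C\hat E[Wa(W)]$, uniformly in $k$.

Repeat until the levels coincide. Initially $k\le C(\eta_{(l)}+\eta'_{(l)})$. Subadditivity, Jensen's inequality and the geometric bound on the number of rounds show that the conditional expectation of $a(\Xi_l)$ is at most $C\big(a(\eta_{(l)})+a(\eta'_{(l)})\big)$. Now apply (4.2) and independence. □

*4.2. A last-exit inequality.* For $\lambda\in[1/2,1)$, let $N$ be an independent variable with $P[N\ge n]=\lambda^n$, $n\geq0$. Define
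$$e_\lambda(z)=P[\text{no contact for the shift }z\text{ at any }l\le N],\qquad K_\lambda=\int(1-e_\lambda(z))\,dz.$$

PROPOSITION 4.2. *There are $R<\infty$ and $\lambda_0<1$ such that, for $\lambda\in[\lambda_0,1)$,*
$$0<K_\lambda\le\frac2{1-\lambda}\int_{|z|\le R}e_\lambda(z)\,dz.$$

PROOF. Put $\Lambda=\sum_{i\ge0}E\lambda^{J_i}\le(1-\lambda)^{-1}$. Decompose according to the last stretch that has a contact at a level not exceeding $N$. Lebesgue measure is invariant for $(Y_i)$, and $N$ is memoryless. Therefore
$$\frac{K_\lambda}\Lambda=E\int_{\mathcal C}\big(\lambda^{l(y)}-\lambda^\Delta\big)\,dy+E\int_{\mathcal C}\lambda^\Delta e_\lambda(y+Z)\,dy<\infty.\tag{4.3}$$

We next bound $K_\lambda$ from below and $e_\lambda$ from above. Let $\chi(\xi)=E[\lambda^\Delta\cos(\xi\cdot Z)]$. The event $\{\Delta=1\}$ has positive probability. On it $Z$ has a density, because $\nu$ has one and $\mathbb P$ is stationary. It follows that
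$$1-\chi(\xi)\ge(1-\lambda)+c\,(1\wedge|\xi|^2).$$
Fix a nonzero smooth function $\varphi\ge0$, supported in the unit ball of $\mathbb R^{d-1}$, with $\hat\varphi\ge0$. Set
$$g(z)=E\sum_{i\ge0}\lambda^{J_i}\varphi(Y_i)=\frac1{(2\pi)^{d-1}}\int\frac{\hat\varphi(\xi)\cos(\xi\cdot z)}{1-\chi(\xi)}\,d\xi .$$
Its maximum is $G:=g(0)$. With $s=(1-\lambda)^{-1/2}$, the bound on $\chi$ gives
$$G\le Ca(s),\qquad G-g(z)\le C\int\hat\varphi(\xi)\frac{1\wedge|\xi|^2|z|^2}{1\wedge|\xi|^2}\,d\xi\le Ca(|z|).$$
Stopping at the first $i$ with $|Y_i|\le1$ shows that $g(z)\le(1-e_\lambda(z))G$. Since $\int g=\Lambda\int\varphi$, we obtain
$$GK_\lambda/\Lambda\ge\int\varphi,\qquad Ge_\lambda(z)\le Ca(|z|).\tag{4.4}$$

Multiply (4.3) by $G$. The first term is then at most
$$C\,E\int_{\mathcal C}a(s)\big(1\wedge s^{-2}\Theta(y)^2\big)\,dy.$$
The integrand is bounded by $a(\Theta(y))$ and tends to zero as $s\to\infty$. By Proposition 4.1, this term vanishes as $\lambda\uparrow1$. The part of the second term with $|y+Z|>R$ is at most
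$$C\,E\int_{\mathcal C}a(\Theta(y))\mathbf 1_{\{\Theta(y)>R\}}\,dy,$$
which tends to zero as $R\to\infty$, uniformly in $\lambda$.

Choose $R$ and $\lambda_0$ so that these two contributions total at most $\frac12\int\varphi$. By (4.4), this is at most $GK_\lambda/(2\Lambda)$. The remaining part of the second term is at most $G\int_{|z|\le R}e_\lambda$, and the proposition follows. □

**5. Two tracers in the same field.** Marks play no role in this section. Write $\nu+z$ for the translate of $\nu$, and define
$$P^=_z=\mathbb E[Q_{\nu,\omega}\otimes Q_{\nu+z,\omega}],\qquad P^\times_z=\mathbb E[Q_{\nu,\omega}]\otimes\mathbb E[Q_{\nu+z,\omega}].$$

LEMMA 5.1. *Stop each path at an a.s. finite stopping time of its own filtration. The laws of the stopped pair under $P_z^=$ and $P_z^\times$ coincide on the event that the two ranges are at distance greater than $1$. In particular, the complementary event has the same probability under both measures.*

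PROOF. Cover each range by the closed dyadic cubes of side $2^{-n}$ that meet it. Partition the event according to the first $n$ for which the two covers are at distance greater than $1$, and according to the two families of cubes. These families determine the coarser ones, so each cell of this countable partition is a product event. On a cell, by (F1), the two quenched laws depend on the field in two deterministic sets at distance greater than $1$. They are independent by (DR). □

Section 4 concerns paths conditioned on $D=\infty$, which is not an event decided at a stopping time. To connect the two settings, let
$$M(t)=P_\nu[D=\infty\mid\pi(s),\ s\le t].$$
By (F1), the path law under $P_\nu$ is locally equivalent to Wiener measure, so this martingale has a continuous version. We have $M(0)\ge p_0$. Put
$$\theta=p_0/2,\qquad \sigma=\inf\{t:M(t)\le\theta\}.$$
Then $\sigma\le D$ and $M(t\wedge\sigma)\ge\theta$. Optional stopping gives $P_\nu[\sigma=\infty]\ge p-\theta>0$. For a path started from $\nu+z$, we apply the same stopping rule to its translate by $-z$. Define
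$$A_k=\int P_z^=\big[U_k<\sigma,\ U_k'<\sigma',\ |X_k-X_k'|\le1\big]\,dz,\qquad k\ge1.$$

THEOREM 5.2. $\ \sup_{n\geq1} n^{-1}\sum_{k=1}^nA_k<\infty$.

PROOF. Take $R$, $\lambda\ge\lambda_0$ and the independent variable $N$ from Section 4.2. Let $\mathcal E_k$ be the event that $k\le N$ and the following hold.

1. $U_k<\sigma$, $U_k'<\sigma'$ and $|X_k-X_k'|\le1$.
2. During $[U_k,U_k+1]$ and $[U_k',U_k'+1]$, respectively, the paths stay below height $(k+1)L$.
3. Both paths then reach height $(N+1)L$. The ranges $\pi[U_k+1,U_{N+1}]$ and $\pi'[U_k'+1,U'_{N+1}]$ lie above height $kL+1$ and are at distance greater than $1$.

These events are disjoint. Indeed, for $k<j\le N$, the third requirement of $\mathcal E_k$ excludes the first requirement of $\mathcal E_j$.

*Upper bound.* Every $\mathcal E_k$ is contained in the event $\mathcal K$ that $\pi[0,\sigma\wedge U_{N+1}]$ and $\pi'[0,\sigma'\wedge U'_{N+1}]$ are within distance $1$. Under $P_z^\times$, given these stopped paths, the probability of $D=D'=\infty$ is at least $\theta^2$. By Lemma 5.1 and (4.1),
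$$\sum_kP_z^=[\mathcal E_k]\le P_z^=[\mathcal K]=P_z^\times[\mathcal K]\le\theta^{-2}p^2\,(1-e_\lambda(z)).\tag{5.1}$$

*Lower bound.* Condition on $\omega$ and on histories satisfying the first requirement. Apply (F2) in a fixed cylinder around each of $X_k,X_k'$. The joint law of $(\pi(U_k+1),\pi'(U_k'+1))$, restricted to the second requirement, dominates
$$c\int_{|w|\le R}(\nu+X_k)\otimes(\nu+X_k+w)\,dw .$$
This lower bound does not depend on $\omega$. The histories involve the field at heights at most $kL$, and the third requirement involves only heights at least $kL+1$. By (DR), stationarity and the lack of memory of $N$,
$$\int P_z^=[\mathcal E_k]\,dz\ge c\lambda^kA_k\int_{|w|\le R}P_w^=[\mathcal F]\,dw.$$
Here $\mathcal F$ is the event that $U_{N+1}<D$, $U'_{N+1}<D'$, and the ranges up to $U_{N+1},U'_{N+1}$ are at distance greater than $1$. Lemma 5.1 and (4.1) give
$$P_w^=[\mathcal F]=P_w^\times[\mathcal F]\ge p^2e_\lambda(w).$$

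Integrating (5.1) and using Proposition 4.2, we arrive at
$$\Big(\sum_k\lambda^kA_k\Big)\int_{|w|\le R}e_\lambda\ \le\ CK_\lambda\ \le\ \frac C{1-\lambda}\int_{|w|\le R}e_\lambda .$$
The integral is positive and finite, so it cancels. Take $\lambda=1-1/n$ for large $n$. □

**6. The construction of an invariant measure.** The process $(\omega_t)$ acts on densities with respect to $\mathbb P$ by
$$\mathcal P_t^*f(\omega)=\int p^\omega(t,y,0)f(T_y\omega)\,dy .$$
These operators are positive and preserve integrals. Under $P_\nu$, the law of $\omega_t$ has density $\mathcal P_t^*1$. Put $f_T=T^{-1}\int_0^T\mathcal P_t^*1\,dt$, so that
$$\|\mathcal P_t^*f_T-f_T\|_{L^1}\le2t/T.\tag{6.1}$$

LEMMA 6.1. *There are a constant $K_0$ and functions $0\le g_n\le f_{K_0n}$ with $\inf_n\mathbb Eg_n>0$ and $\sup_n\mathbb Eg_n^2<\infty$.*

PROOF. On $\{D=\infty\}$ we have $U_k\le U_{N_k}$, so $\sup_kU_k/k<\infty$ a.s. by Lemma 3.2. Choose $K_0$ such that
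$$q:=P_\nu[\sigma=\infty,\ U_k+1\le K_0k\text{ for all }k\ge1]>0.$$
Let $I_k(s)$ be the event that $\pi$ stays in $B(X_k,r)$ during $[U_k,U_k+s]$. Define measures $m_k$ on $\Omega$ by
$$m_k(F)=E_\nu\Big[\int_{1/2}^1F(\omega_{U_k+s})\mathbf 1_{I_k(s)}\,ds;\ U_k<\sigma,\ U_k+1\le K_0k\Big].$$
Each has mass at least $\varepsilon q/2$. On $I_k(s)$ we have $U_k+s<U_{k+1}$, so different $k$ use disjoint sets of times. Hence
$$\sum_{k\le n}m_k\le K_0n\,f_{K_0n}\,\mathbb P.$$

For $B\subset\mathbb R^{d-1}$, let
$$h_k(B;\omega)=\int Q_{\nu+z,\omega}[U_k<\sigma,\ X_k^\perp\in B]\,dz.$$
If $B$ has diameter at most $1$, stationarity gives $\mathbb E\,h_k(B)^2\le|B|A_k$. Thus $\mathbb E\,h_k(B_r)^2\le CA_k$, where $B_r$ is the ball of radius $r$ about $0$ in $\mathbb R^{d-1}$.

By (F2), for $F\ge0$,
$$m_k(F)\le C\int E_\nu\big[F(T_y\omega);\ U_k<\sigma,\ |X_k-y|\le r\big]\,dy.$$
Substitute $T_{-y}\omega$ for $\omega$ and integrate over $y^\perp$. This gives
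$$\frac{dm_k}{d\mathbb P}(\omega)\le C\int_{|t-kL|\le r}h_k(B_r;T_{-te_1}\omega)\,dt.$$
The square of the $L^2$ norm of this density is therefore at most $CA_k$. Set $g_n=(K_0n)^{-1}\sum_{k\le n}dm_k/d\mathbb P$ and apply Theorem 5.2. □

PROPOSITION 6.2. *There is a probability density $H$ with $\mathcal P_t^*H=H$ for all $t\geq0$.*

PROOF. A subsequence of $(g_n)$ converges weakly in $L^2$ to some $g\ge0$ with $\mathbb Eg>0$. By Mazur's lemma, there are convex combinations $\tilde g_j$ of the $g_n$, $n\ge2^j$, converging to $g$ a.s. Let $\tilde f_j$ be the same combinations of the $f_{K_0n}$, and let $f=\liminf_j\tilde f_j$. Then $f\ge g$ and $\mathbb Ef\le1$.

Fix $t$. By (6.1), the norms $\|\mathcal P_t^*\tilde f_j-\tilde f_j\|_{L^1}$ are summable, so these differences tend to zero a.s. Fatou's lemma gives $\mathcal P_t^*f\le f$. The two sides have the same finite integral, so they are equal. Take $H=f/\mathbb Ef$. □

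**7. The proof of ergodicity and the law of large numbers.**

PROOF OF THEOREM 2.1. The remaining argument is that of Kozlov [7]. Since $H=\mathcal P_1^*H$ and $p^\omega>0$, the set $\{H>0\}$ agrees a.s. with the shift-invariant set
$$\{\omega:\ H(T_y\omega)>0\text{ for a set of }y\text{ of positive measure}\}.$$
Ergodicity of $\mathbb P$ gives $H>0$ a.s.

Let $A\subset\Omega$ be invariant for the Markov process $(\omega_t)$. Positivity of $p^\omega$ gives $\mathbf 1_A\circ T_y=\mathbf 1_A$ a.s. for almost every $y$. Such $y$ form a group, so this holds for every $y$, and $A$ is trivial. Thus $(\omega_t)$ is ergodic under $\mu$, and so is $\mathbf u(\pi(t))=\omega_t(0)$. Any other invariant density defines a stationary law absolutely continuous with respect to $\mu$, and therefore equals $H$.

Finally, $\pi(t)-\int_0^t\omega_s(0)\,ds$ is a Brownian motion. The ergodic theorem gives $\pi(t)/t\to\mathbf v_*$ $\mu$-a.s., hence $P_0$-a.s. Since $S<\infty$ with positive probability, $\mathbf v_*\cdot\ell\ge c_*$. □

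PROOF OF COROLLARY 2.2. If $\pi(t)/t$ tends to a fixed vector $\mathbf v\ne0$ with positive probability, then (B) holds with $\ell=\mathbf v/|\mathbf v|$ and $c_*=|\mathbf v|/2$. Together with Theorem 2.1, this proves (i).

For (ii), Goergen ([5], Theorem 3.8) proved that, for a bounded, uniformly Lipschitz field satisfying (DR), $\pi(t)/t$ converges $P_0$-a.s. to a limit taking at most two values. Either this limit vanishes a.s., or (B) holds and Theorem 2.1 applies. □

## APPENDIX A

**Proof of Lemma 3.2.** The law of large numbers gives $\pi_1(U_{N_j})/U_{N_j}\to L\hat EW/\hat E\tau$, $\hat P$-a.s. By the choice of $b$, we have $\hat P[S<\infty]>0$. The limit is therefore positive, and $\hat E\tau<\infty$. By (F3),
$$\hat P[\eta>k+2]\le\hat P[\tau>c_0k]+p^{-1}e^{-c_0k}.\tag{A.1}$$
Hence $\hat E\eta<\infty$.

Now assume (LB). By (A.1) it suffices to show $\hat E[\tau\log(e+\tau)]<\infty$. Starting at a positive height can only decrease $S$, so
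$$\sum_n n^{-1}P_\nu[S\ge\delta n]<\infty\qquad\text{for every }\delta>0.\tag{A.2}$$

We first treat $W$. Reaching height $nL$ requires at least $n$ exits from unit balls. Also, $S\ge D$ whenever $1/c_*\le D<\infty$. For large $n$, therefore,
$$\gamma_n-\gamma=\varepsilon P_\nu[U_n<D<\infty]\le e^{-c_0n}+P_\nu[S\ge c_0n].$$
Thus $\sum_n(\gamma_n-\gamma)/n<\infty$. The renewal identity $\sum_{k\le n}\gamma_k\hat P[W>n-k]=1=\gamma\hat EW$ yields
$$\gamma\sum_{j>n}\hat P[W>j]=\sum_{k\le n}(\gamma_k-\gamma)\hat P[W>n-k]\le(\gamma_{\lceil n/2\rceil}-\gamma)\hat EW+n\hat P[W>n/2].$$
Dividing by $n$ and summing gives
$$\hat E[W\log(e+W)]<\infty.\tag{A.3}$$

Next choose $K\ge2$ with $c_*(K-1)\ge L(2\hat EW+1)$. Call piece $i$ *slow* if $\tau_i>Ki$ and $W_i\le i$, and let $q_i$ be the probability of this event. Take $n$ so large that $\sum_{i\ge n}q_i\le1/4$. For $i\ge n$, consider the event that piece $i$ is the first slow piece with index at least $n$, and that $N_{i-1}\le2i\hat EW$. These events are disjoint. By independence and Markov's inequality, the $i$th has probability at least $q_i/4$. On it, $S\ge U_{N_i}\ge n$. Consequently,
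$$\sum_{i\ge n}\hat P[\tau>Ki]\le4\hat P[S\ge n]+\sum_{i\ge n}\hat P[W>i].$$
Divide by $n$, sum, and use (A.2) and (A.3). □

## APPENDIX B

**Proof of Lemma 3.3.** In the plane, typical forward paths form barriers that a large sideways excursion must cross. We use this to bound the sideways extent of a piece in terms of its width.

We know that $\hat E\rho<\infty$, and $\rho>0$ a.s. Let $\Phi(t)=t\wedge t^2$ and $\delta=1/128$. Define $s_j$, $j\ge0$, by
$$2^j\hat E\,\Phi(\rho/s_j)=\delta.$$
Then $\sqrt2\,s_j\le s_{j+1}\le2s_j$. In Steps 1–3, $j$ is large, $h=2^j$ and $s=s_j$.

*Step 1. A typical tube.* Except with probability $\delta$, each of the first $h$ pieces has $\rho\le s$. The increments of $\mathsf y$ over these pieces are centred. After truncation to $\{\rho\le s\}$, their means sum to at most $\delta s$ in absolute value, and their variances sum to at most $\delta s^2$. By Kolmogorov's inequality, their traces lie in $\{|\mathsf y|\le3s\}$ with probability at least $1-2\delta$.

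Let $\Pi=\{|\mathsf y|<4s,\ 1<x_1<hL\}$. Since $p\ge63/64$, the path under $P_\nu$ leaves $\Pi$ through its top with probability at least $p(1-2\delta)\ge31/32$.

*Step 2. Barriers.* Let $\psi(x)$ be the $Q_{x,\omega}$-probability of leaving $\Pi$ other than through the top. Call $\Pi$ *good* if $\int\psi\,d\nu\le1/8$. This event depends only on the field in $\Pi$, and by Step 1 it has probability at least $3/4$.

Suppose that $\Pi$ is good. Doob's inequality for the martingale $\psi(\pi(t))$ shows that there is a curve in $\Pi$, from the support of $\nu$ to the top, along which $\psi<1/4$. A path crossing $\Pi$ from side to side, with heights in $(b+3,hL)$, must meet this curve. After it does so, it leaves $\Pi$ through the top with probability at least $3/4$. Such a crossing therefore has quenched probability at most $1/4$, whatever the starting point on the near side and whatever the field outside $\Pi$.

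Translate $\Pi$ down by $L$ and sideways, to obtain $k$ copies occupying $(10i-8)s<\mathsf y<10is$, $1\le i\le k$. They are at mutual distance at least $1$, so they are good independently. The crossing bound for each copy, which is $1/4$ or $1$, has mean at most $1/2$. Under $\hat P$, the heights up to time $U_{h-2}$ lie in $(1,(h-2)L]$, within the range covered by the barriers. The strong Markov property, applied also on the opposite side of the origin, gives
$$\hat P\Big[\sup_{t\le U_{h-2}}|\mathsf y(\pi(t))|\ge10ks\Big]\le C2^{-k}.\tag{B.1}$$

*Step 3. A single piece.* Fix $j_0$ with $2^{j_0}\ge2\hat EW+3$. Put $n=2^{j-j_0}$ and $q=\hat P[\rho\ge20ks,\ W\le n]$. For $i\le n$, consider the event that piece $i$ is the first of this type and that $N_{i-1}\le2n\hat EW$. Its probability is at least $q(1/2-(i-1)q)$. These events are disjoint, and each implies the event in (B.1). Hence $\min(nq,1)\le C2^{-k}$. After shifting the index $j$, we obtain constants $C_1,k_0$ such that
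$$\hat P[\rho\ge C_1ks_j,\ W\le2^j]\le C2^{-j-k}\qquad\text{for all large }j\text{ and }k\ge k_0.\tag{B.2}$$

*Step 4. Summation over scales.* Let $I_j=\{2^{j-1}<W\le2^j\}$, $\mu_j=2^j\hat P[I_j]$ and $v_j=2^{-j}s_j^2$. By (A.3), $\sum_j(1+j)\mu_j<\infty$. Split the values of $\rho$ at $C_1(k_0+\lceil\sqrt j\,\rceil)s_j$ and apply (B.2). For large $j$,
$$\hat E[\rho^2;I_j]\le\alpha_jv_j,\qquad \alpha_j=C\big((1+j)\mu_j+j2^{-\sqrt j}\big).$$
By (B.2), the left side is finite for every $j$. Enlarging finitely many $\alpha_j$, we may assume that the inequality holds for all $j$, with $\alpha_j\ge\mu_j$ and $\sum_j\alpha_j<\infty$. The Cauchy–Schwarz inequality then gives $\hat E[\rho;I_j]\le\alpha_j2^{-j}s_j$.

In the definition of $s_j$, use $\Phi(t)\le t^2$ on $I_i$ for $i<j$, and $\Phi(t)\le t$ for $i\ge j$. Since $2^{-i}s_i$ is nonincreasing,
$$\delta\le\frac1{v_j}\sum_{i<j}\alpha_iv_i+\sum_{i\ge j}\alpha_i .$$
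For large $j$, therefore, $v_j\le(2/\delta)\sum_{i<j}\alpha_iv_i$. The discrete Gronwall inequality shows that $(v_j)$ is bounded. Thus $\hat E\rho^2\le\sum_j\alpha_jv_j<\infty$. □

## REFERENCES

[1] ARONSON, D. G. (1968). Non-negative solutions of linear parabolic equations. *Ann. Scuola Norm. Sup. Pisa* **22** 607–694.

[2] BERGER, N., COHEN, M. and ROSENTHAL, R. (2016). Local limit theorem and equivalence of dynamic and static points of view for certain ballistic random walks in i.i.d. environments. *Ann. Probab.* **44**. arXiv:1405.6819.

[3] BERGER, N. and ZEITOUNI, O. (2008). A quenched invariance principle for certain ballistic random walks in i.i.d. environments. In *In and Out of Equilibrium 2*. Birkhäuser, Basel.

[4] BOLTHAUSEN, E. and SZNITMAN, A.-S. (2002). On the static and dynamic points of view for certain random walks in random environment. *Methods Appl. Anal.* **9** 345–375.

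[5] GOERGEN, L. (2006). Limit velocity and zero–one laws for diffusions in random environment. *Ann. Appl. Probab.* **16**. arXiv:math/0512061.

[6] KOMOROWSKI, T. and KRUPA, G. (2004). On stationarity of Lagrangian observations of passive tracer velocity in a compressible environment. *Ann. Appl. Probab.* **14**. arXiv:math/0503534.

[7] KOZLOV, S. M. (1985). The method of averaging and walks in inhomogeneous environments. *Russian Math. Surveys* **40** 73–145.

[8] LINDVALL, T. (1992). *Lectures on the Coupling Method*. Wiley, New York.

[9] MATHIEU, P. and PIATNITSKI, A. (2016). Steady states, fluctuation-dissipation theorems and homogenization for diffusions in a random environment with finite range of dependence. arXiv:1601.02944.

[10] OPENAI (2026). Directional transience implies ballisticity. Preprint, github.com/openai/math.

[11] OPENAI (2026). A directional zero–one law for finite-range-dependent random environments. Preprint, github.com/openai/math.

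[12] PERETZ, T. (2022). Environment viewed from the particle and slowdown for ballistic RWRE in low dimensions. arXiv:2204.12238.

[13] RASSOUL-AGHA, F. and SEPPÄLÄINEN, T. (2009). Almost sure functional central limit theorem for ballistic random walk in random environment. *Ann. Inst. H. Poincaré Probab. Statist.* **45**. arXiv:0705.4116.

[14] SCHMITZ, T. (2006). Diffusions in random environment and ballistic behavior. *Ann. Inst. H. Poincaré Probab. Statist.* **42** 683–714.

[15] SHEN, L. (2003). On ballistic diffusions in random environment. *Ann. Inst. H. Poincaré Probab. Statist.* **39** 839–876.

[16] SPITZER, F. (1976). *Principles of Random Walk*, 2nd ed. Springer, New York.

[17] SZNITMAN, A.-S. and ZERNER, M. (1999). A law of large numbers for random walks in random environment. *Ann. Probab.* **27** 1851–1869.
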